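\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\begin{document}
\title{The faster diffuser wins in Lotka--Volterra competition\\ with branching noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study two competing populations on $\Z^d$ that are subject to Feller branching noise and differ only in their diffusion rates. We prove that the faster one drives the slower one to extinction. This holds in every dimension, for every growth rate, every noise intensity and every pair of distinct diffusion rates. The proof combines a concavity property of the expected frequency in the neutral model with a block construction. In finite homogeneous habitats, we show that the faster population outlives the slower one with probability strictly larger than its initial frequency.
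\end{abstract}

\section{Introduction}

Consider two populations that share a homogeneous habitat, reproduce and compete in the same way, and move at different rates $a>b>0$. When the habitat is $\Z^d$ and the randomness of births and deaths is described by Feller's diffusion approximation, their densities solve
\begin{equation}\label{syst}
\begin{cases}
du_t(x)=\big[a\Delta u_t+u_t(\theta-u_t-v_t)\big](x)\,dt+\sqrt{2u_t(x)}\,dB_t(x),\\[1mm]
dv_t(x)=\big[b\Delta v_t+v_t(\theta-u_t-v_t)\big](x)\,dt+\sqrt{2v_t(x)}\,dB'_t(x).
\end{cases}
\end{equation}
Here $\theta>0$, $\Delta$ is the discrete Laplacian, and the Brownian motions are independent.

Without noise, neither population is selected: every constant pair with $u+v=\theta$ is an equilibrium. If the growth rate varies in space, a classical theorem of Hastings \cite{Has} and Dockery, Hutson, Mischaikow and Pernarowski \cite{DHMP} says that in a bounded habitat the slower population wins. Our question is whether noise alone selects a diffusion rate, and which one.

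The expected answer is that noise favors the faster population. It goes back in spirit to Hamilton and May \cite{HM}. Kessler and Sander \cite{KS} found the effect in simulations of a logistic model, and attributed it to the deaths caused by density fluctuations. Waddell, Sander and Doering \cite{WSD} reported from simulations that in a homogeneous habitat the faster disperser always defeats the slower one. Pigolotti and Benzi \cite{PB} neglected the fluctuations of $u+v$, obtained a closed equation for the frequency $u/(u+v)$, and showed that its mean increases. Lin, Kim and Doering \cite{LKD} found the same advantage by asymptotic expansions for large populations. These works concern individual-based models, of which \eqref{syst} is the Feller diffusion version. To our knowledge, exclusion has not been proved for these models or for \eqref{syst} in any range of parameters where the slower population can live alone.

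The closest rigorous results deal with other situations. For a single population, Etheridge \cite{Eth} proved survival when $\theta$ is large, and Hutzenthaler and Wakolbinger \cite{HW} described the long time behavior. Blath, Etheridge and Meredith \cite{BEM} obtained coexistence of two populations when competition between them is weak. Durrett and Remenik \cite{DR} studied the evolution of dispersal distance for perturbations of the voter model. In the deterministic system with strong competition between the species, fronts move in favor of the faster one \cite{GN,Ken}, but this comes from bistability, which is absent here.

We prove that $v$ dies out for all $d\geq1$, $\theta>0$ and $a>b>0$. No parameter is assumed small or large, and the total density is allowed to fluctuate. The starting point is that the frequency $u/(u+v)$ is concave in $u$ and convex in $v$. We show that a suitably weighted expected frequency $F(u,v)$, computed at any later time in the model with equal rates, keeps this property. By Jensen's inequality, spreading out $u$ is better for $u$ than translating it at random. Translating $u$ is equivalent to translating $v$ the opposite way. By Jensen's inequality again, this is better for $u$ than spreading out $v$. The gap in these inequalities shows that the two populations meet only finitely often at a given place. A percolation argument then shows that so few meetings cannot stop $u$.

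Section \ref{sec:setting} states the assumptions and the main result, and Section \ref{sec:bio} expresses it in biological parameters. The proof occupies Section \ref{sec:proof}. Finite habitats are treated in Section \ref{sec:finite}, and Section \ref{sec:concl} lists some remaining questions.

\section{Setting of the problem for two branching populations}\label{sec:setting}

We first fix the state space and recall what is known for one population. The result is Theorem \ref{thm:main}.

\subsection{System and assumptions}

Let $\xi_1,\dots,\xi_d$ be the basis vectors of $\Z^d$, let $\mathcal E=\{\pm\xi_1,\dots,\pm\xi_d\}$, and let $|x|$ be the $\ell^1$ norm. We write $\one_x$ for the indicator function of $\{x\}$, $\tau_xf=f(\cdot+x)$, and
\[
\Delta f=\frac1{2d}\sum_{\xi\in\mathcal E}(\tau_\xi f-f),\qquad
\la f,g\ra=\sum_xf(x)g(x),\qquad \la f\ra=\la f,1\ra,\qquad
\|f\|=\sum_xe^{-|x|}|f(x)|.
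\]
Solutions take values in $\mathcal X^2$, where $\mathcal X=\{f\geq0:\|f\|<\infty\}$. The total density is $n=u+v$.

A population that is alone and moves at rate $D>0$ solves
\begin{equation}\label{single}
dw_t(x)=\big[D\Delta w_t+w_t(\theta-w_t)\big](x)\,dt+\sqrt{2w_t(x)}\,dB_t(x).
\end{equation}
We use the following results from \cite[Section 3 and Theorems 2, 3, 5]{HW}.
\begin{itemize}
\item[(H1)] Equation \eqref{single} has a unique strong solution, with continuous paths in $\mathcal X$. It increases with $w_0$ and $\theta$. It is the increasing limit of the solutions on finite boxes with zero boundary values.
\item[(H2)] If $(w_t)$ and $(f_t)$ solve \eqref{single} from $w$ and from a finitely supported $f$, then $\E e^{-\la w_t,f\ra}=\E e^{-\la w,f_t\ra}$.
\item[(H3)] There is a translation invariant stationary law $\nu_D$ on $\mathcal X$, the \emph{upper invariant measure}, such that $w_t$ converges in law to $\nu_D$ whenever the law of $w_0$ is translation invariant and $w_0\neq0$ almost surely.
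\end{itemize}
We call the rate $D$ \emph{viable} if $\nu_D$ is not the point mass $\delta_0$ at the zero configuration. Any given rate is viable when $\theta$ is large enough \cite{Eth}.

\begin{assumption}[Initial data]\label{ass:init}
The law of $(u_0,v_0)$ is translation invariant, $\E\, n_0(0)<\infty$, and almost surely $u_0$ is not identically zero.
\end{assumption}

\begin{assumption}[Viability]\label{ass:viable}
The slower rate $b$ is viable.
\end{assumption}

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $d\geq1$, $\theta>0$ and $a>b>0$. Under Assumption \ref{ass:init}, the solution of \eqref{syst} satisfies
\[
\lim_{t\to\infty}\E\, v_t(x)=0\qquad\text{for all }x\in\Z^d.
\]
If Assumption \ref{ass:viable} also holds, then $a$ is viable and $(u_t,v_t)$ converges in law to $\nu_a\otimes\delta_0$.
\end{theorem}

Thus a population that would persist forever on its own is replaced by any faster variant, however low the initial density of that variant.

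\begin{remark}\label{rem:trivial}
If $b$ is not viable, then $v$ is dominated by a solution of \eqref{single} that tends to zero, and the first assertion follows from the moment bounds in Section \ref{sec:prelim}. We claim nothing about $u$ in that case. The content of the theorem is the case where Assumption \ref{ass:viable} holds.
\end{remark}

\section{Application to a biological example}\label{sec:bio}

Take two strains with the same growth rate $r$, carrying capacity $K$ per site and demographic variance $\sigma^2$, and with motilities $D_1>D_2>0$. Their abundances solve
\begin{equation}\label{bio}
\begin{cases}
dU=\big[D_1\Delta U+rU\big(1-\frac{U+V}K\big)\big]dt+\sigma\sqrt U\,dB,\\[1mm]
dV=\big[D_2\Delta V+rV\big(1-\frac{U+V}K\big)\big]dt+\sigma\sqrt V\,dB'.
\end{cases}
\end{equation}
Set $\omega=\sigma\sqrt{r/(2K)}$ and $(u_{\omega t},v_{\omega t})=\frac r{\omega K}(U_t,V_t)$. This turns \eqref{bio} into \eqref{syst}, with $a=D_1/\omega$, $b=D_2/\omega$ and $\theta=\sqrt{2rK}/\sigma$. Theorem \ref{thm:main} gives the following.

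\begin{corollary}
Let $r,K,\sigma>0$ and $0<p<1$, and start \eqref{bio} from $U_0\equiv pK$, $V_0\equiv(1-p)K$. Then $\E V_t(x)\to0$ for every $x$.
\end{corollary}

For $\sigma=0$ these initial data are stationary. The deterministic model therefore gives the wrong long time answer for every positive noise level.

\section{Proof of exclusion}\label{sec:proof}

The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{Preliminary facts}\label{sec:prelim}

For nonnegative numbers, $\big(\mathrm{sgn}(u-u')+\mathrm{sgn}(v-v')\big)(uv-u'v')\geq0$. Hence the Yamada--Watanabe argument, as in \cite[Lemma 3.3]{HW}, shows that two solutions of \eqref{syst} with the same noise satisfy
\begin{equation}\label{stab}
\E\big(\|u_t-u'_t\|+\|v_t-v'_t\|\big)\leq e^{Ct}\,\E\big(\|u_0-u'_0\|+\|v_0-v'_0\|\big).
\end{equation}
The same holds with the weight $e^{-2|x|}$ in place of $e^{-|x|}$. As for one population, this yields a unique strong solution, which is strong Markov. Each component is dominated by the solution of \eqref{single} with the same rate, data and noise. In particular, a component that is identically zero at some time remains so.

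Under Assumption \ref{ass:init}, put $m_k(t)=\E\,n_t(0)^k$. For bounded data, It\^o's formula, translation invariance and H\"older's inequality give $m_k'\leq C(1+m_k)-km_k^{1+1/k}$. So $m_k$ is bounded on $[1,\infty)$ independently of the data, and this extends to all data by \eqref{stab}. Consequently the laws of the shifted paths $(u_{t+\cdot},v_{t+\cdot})$, $t\geq1$, are tight for locally uniform convergence of each coordinate. Their limits, and the limits of their averages, are laws of translation invariant solutions of \eqref{syst}.

\begin{lemma}\label{lem:pos}
For any initial data, almost surely and for almost every $t$, we have $u_t(0)>0$ if $u_t\neq0$, and $v_t(\xi_1)\neq v_t(0)$ if $v_t\neq0$. The same holds with $u$ and $v$ exchanged.
\end{lemma}

\begin{proof}
The process $u(x)$ has quadratic variation $2\int u_s(x)\,ds$, so its local time at $0$ vanishes \cite[Lemma IX.3.3]{RY}. Tanaka's formula then gives $\int\one_{\{u_t(x)=0\}}\sum_{\xi}u_t(x+\xi)\,dt=0$. Thus, for almost every $t$, a zero of $u_t$ propagates to all sites, and likewise for $v_t$. Next, the quadratic variation of $v(\xi_1)-v(0)$ does not charge the zero set of this process. Hence $v_t(0)=0$, and so $v_t=0$, at almost every time in that set.
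\end{proof}

Recall that a Feller diffusion $dZ=(\iota(t)+\theta Z)\,dt+\sqrt{2Z}\,dW$, with deterministic and compactly supported immigration $\iota\geq0$, dies out with probability
\begin{equation}\label{feller}
\exp\Big(-\theta\Big(Z_0+\int\iota\Big)\Big).
\end{equation}

\begin{lemma}\label{lem:single}
Let $D$ be viable. Then $\nu_D$-almost surely $w(0)>0$ and $\la w\ra=\infty$. Let $(f_t)$ solve \eqref{single} from a finitely supported $f\neq0$, and put $q(f)=\int e^{-\la w,f\ra}d\nu_D(w)<1$. Then, for every $\lambda>0$,
\[
\lim_{t\to\infty}\E e^{-\lambda\la f_t\ra}=\lim_{t\to\infty}\Prob(\la f_t\ra\leq1)=\Prob\big((f_t)\text{ dies out}\big)=q(f).
\]
\end{lemma}

\begin{proof}
The law $\nu_D(\cdot\mid w\neq0)$ is stationary, so it equals $\nu_D$ by (H3). Lemma \ref{lem:pos} and translation invariance give the first assertion. The first limit follows from (H2) and (H3) with $w\equiv\lambda$. It does not depend on $\lambda$, which gives the second limit. Finally, comparison of the total mass with a Feller diffusion and \eqref{feller} give $\Prob(f_t=0)\leq\E e^{-\theta\la f_t\ra}\leq\Prob((f_t)\text{ dies out})$.
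\end{proof}

\subsection{Estimates}\label{sec:est}

For $\eta,R>0$, define the open subset of $\mathcal X^2$
\[
\mathcal O(\eta,R)=\big\{(u,v):\ u(0)>\eta,\ |v(\xi_1)-v(0)|>\eta,\ \|u+v\|<R\big\}.
\]
The main estimate is the following.

\begin{proposition}\label{prop:est}
Under Assumptions \ref{ass:init} and \ref{ass:viable}, the rate $a$ is viable, and for all $\eta,R>0$,
\[
\alpha_0:=\liminf_{t\to\infty}\E\big[1-e^{-u_t(0)}\big]>0,\qquad
\int_0^\infty\Prob\big((u_t,v_t)\in\mathcal O(\eta,R)\big)\,dt<\infty.
\]
\end{proposition}

We prove it after three lemmas on a discrete approximation in which the concavity is explicit.

Let $h>0$ be small, $\kappa=2h$ and $M=\lfloor(1+\theta h)/\kappa^2\rfloor$. Give each site $M$ slots. The \emph{lottery} applied to $(u,v)$ fills the slots independently. A slot at $x$ stays empty with probability $e^{-\kappa n(x)}$. Otherwise it receives type 1 or type 2, with probabilities $u(x)/n(x)$ and $v(x)/n(x)$. Let $\tilde u(x)$ and $\tilde v(x)$ be $\kappa$ times the numbers of slots of each type at $x$. Put
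\[
\gamma=\frac{a-b}2,\qquad \bar a=\frac{a+b}2,\qquad P_b=I+hb\Delta,\qquad J=I+h\gamma\Delta,\qquad P=JP_b .
\]
We consider two Markov chains, with the following steps:
\[
\text{true chain: }(u,v)\mapsto(J^2P_b\tilde u,\,P_b\tilde v),\qquad\quad
\text{neutral chain: }(u,v)\mapsto(P\tilde u,\,P\tilde v).
\]
Up to errors $O(h^2(1+n)^3)$, the variable $\tilde u-u$ has mean $hu(\theta-n)$, variance $2hu$, zero covariance with $\tilde v$ and zero fourth moment. The binomial moments also give $\E\tilde u^k\leq u^k+C_kh(1+u^k)$. The same is true for $\tilde v$. So, for bounded data, all moments are bounded over $O(1/h)$ steps, uniformly in $x$. By the usual diffusion approximation \cite[Chapters 4 and 7]{EK} and uniqueness, the true chain with time step $h$ converges in law to \eqref{syst}. The neutral chain converges to \eqref{syst} with both rates equal to $\bar a$. First moment bounds control the spatial tails. Hence at fixed times the convergence holds in $\mathcal X^2$, and for finitely supported data the total masses converge too.

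A \emph{list} is a finite sequence $\Gamma=(\phi_1,\dots,\phi_m)$ of finitely supported nonnegative functions. Its \emph{path} $(g_s)_{0\leq s\leq m}$ is the piecewise linear interpolation of $g_j=\phi_1+\dots+\phi_j$, with $g_0=0$. Its \emph{mass} is $\la g_m\ra$. Define
\[
\Phi_\Gamma(u,v)=\int_0^me^{-\la u+v,g_s\ra}\,d\la u,g_s\ra .
\]
Throw independent Poisson points of types 1 and 2 on $[0,m]$, with intensities $d\la u,g_s\ra$ and $d\la v,g_s\ra$. Then $\Phi_\Gamma$ is the probability that there is a point and that the first one has type 1.

Let $F_0(u,v)=\frac{u(0)}{n(0)}(1-e^{-n(0)})$, with value $0$ if $n(0)=0$. Let $F_k(u,v)$ be the expectation of $F_0$ after $k$ steps of the neutral chain started from $(u,v)$. The next lemma ranks the potential ancestors of an individual. This idea is due to Neuhauser \cite{Neu} for the multitype contact process, and a related ordering for the logistic Feller diffusion appears in \cite{LPW}. For one population, concave test functions were used in \cite[Proposition 2.2]{HW}.

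\begin{lemma}\label{lem:list}
There is a Markov chain of lists $(\Gamma_k)$, with $\Gamma_0=(\one_0)$ and with a law not depending on $(u,v)$, such that $F_k(u,v)=\E\,\Phi_{\Gamma_k}(u,v)$. In particular, $F_k$ is concave in $u$ and convex in $v$.
\end{lemma}

\begin{proof}
Fix a list $\Gamma$. Attach to each slot at $x$ an independent Poisson process on $[0,m]$, with intensity $\kappa\,d(Pg_s)(x)$. Order the slots that receive a point according to their first points, and let $x_1,x_2,\dots$ be their sites. Set $\Gamma'=(\kappa\one_{x_1},\kappa\one_{x_2},\dots)$. This defines the transition of the chain.

Now perform an independent lottery. Since $P$ is symmetric, the points attached to slots of types 1 and 2 have intensities $d\la P\tilde u,g_s\ra$ and $d\la P\tilde v,g_s\ra$. Consider the event that some listed slot is nonempty and that the first such slot has type 1. Given the lottery, its probability is $\Phi_\Gamma(P\tilde u,P\tilde v)$. Given the Poisson processes, its probability is
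\[
\sum_j\frac{u(x_j)}{n(x_j)}\big(1-e^{-\kappa n(x_j)}\big)\prod_{i<j}e^{-\kappa n(x_i)}=\Phi_{\Gamma'}(u,v).
\]
The representation follows by induction.

Each $\Phi_\Gamma$ is convex in $v$, as a mixture of exponentials. It is concave in $u$ because
\[
\Phi_\Gamma(u,v)=1-e^{-\la u+v,g_m\ra}-\Phi_\Gamma(v,u).\qedhere
\]
\end{proof}

The sum of the entries of $\Gamma_k$ evolves by $P$ followed by the lottery with one type. It therefore converges to the solution $(f_t)$ of \eqref{single} with rate $\bar a$ and $f_0=\one_0$.

With $g$ the path of $\Gamma_k$, define
\[
G_k(U,V)=\E\int e^{-\la U,g_s\ra}\Big(e^{-\la V,g_s\ra/2}-e^{-\la\tau_{\xi_1}V,g_s\ra/2}\Big)^2d\la U,g_s\ra .
\]

\begin{lemma}\label{lem:jensen}
If the law of $(U,V)$ is translation invariant, then
\[
\E F_k(JU,V)\geq\E F_k(U,JV)+\frac{h\gamma}{2d}\,\E\, G_k(U,V).
\]
\end{lemma}

\begin{proof}
Write $J=\sum_\xi j_\xi\tau_\xi$, where $j_0=1-h\gamma$ and $j_\xi=h\gamma/(2d)$ for $\xi\in\mathcal E$. Concavity, translation invariance and the symmetry of $j$ give
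\[
\E F_k(JU,V)\geq\sum_\xi j_\xi\,\E F_k(\tau_\xi U,V)=\sum_\xi j_\xi\,\E F_k(U,\tau_\xi V).
\]
For real numbers $y_\xi$, we have
\[
\sum_\xi j_\xi e^{-y_\xi}\geq\exp\Big(-\sum_\xi j_\xi y_\xi\Big)+j_{\xi_1}\big(e^{-y_0/2}-e^{-y_{\xi_1}/2}\big)^2 .
\]
Indeed, $j_0\geq j_{\xi_1}$ for small $h$. We rewrite $j_{\xi_1}(e^{-y_0}+e^{-y_{\xi_1}})$ as $2j_{\xi_1}e^{-(y_0+y_{\xi_1})/2}$ plus the last term, and apply Jensen's inequality to what remains. It suffices to take $y_\xi=\la\tau_\xi V,g_s\ra$ in the integral defining $\Phi_{\Gamma_k}$.
\end{proof}

Let $(u^j,v^j)$ be the true chain with translation invariant data, and put $(U^j,V^j)=(P\tilde u^j,P_b\tilde v^j)$. A true step leads to $(JU^j,V^j)$, and a neutral step would lead to $(U^j,JV^j)$. Summing Lemma \ref{lem:jensen} over the steps gives
\begin{equation}\label{telescope}
\E F_0(u^N,v^N)\geq\E F_N(u^0,v^0)+\frac{h\gamma}{2d}\sum_{j=0}^{N-1}\E\, G_{N-1-j}(U^j,V^j).
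\end{equation}

We need lower bounds on $F_k$ and $G_k$ that do not degenerate for large $k$. For $\mu,\delta\in(0,1]$, call a list \emph{$(\mu,\delta)$-localized at $y$} if, for some $s$,
\[
g_s(y)=\mu\qquad\text{and}\qquad\sum_{x\neq y}e^{|x-y|}g_s(x)\leq\delta\mu .
\]

\begin{lemma}\label{lem:loc}
For every $\delta\in(0,1]$ there are $r,\mu\in(0,1]$ and $c>0$ such that the following holds for all small $h$. Start the chain of lists from any list of mass at least $1$ whose entries have the form $\kappa\one_x$. After $\ell=\lceil r/h\rceil$ steps, it is $(\mu,\delta)$-localized at some site with probability at least $c$.
\end{lemma}

\begin{proof}
In this proof the constants do not depend on $h\leq r\leq1$. Take one copy of the slots for each step. Draw an edge from an entry or slot at $x'$ to a slot at $x$ of the next generation with probability $1-\exp(-\kappa^2P\one_{x'}(x))$, independently for all pairs. The chain can be realized so that an edge records that the former gives a Poisson point to the latter. Then, in each generation, the descendants of the first $j$ initial entries form an initial segment of the list.

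The number of descendants of one entry is dominated by a Galton--Watson process with Poisson offspring of mean $1+\theta h$. From $1-e^{-z}\leq z/(1+z/2)$, this process survives $\ell$ generations with probability at most $2(1+\theta h)^\ell/\ell\leq C\kappa/r$. Let $E_j$ be the event that the first $j-1$ entries have no descendant in generation $\ell$, and at most $1/\kappa$ descendants in each earlier generation. By the survival bound and Doob's inequality, there is $c_0\in(0,1]$ such that $\Prob(E_j)\geq\frac12$ for $j\leq c_0r/\kappa$.

Condition on the set of these descendants, and suppose that $E_j$ holds. Edges leaving the other slots keep their law. Let $y$ be the site of entry $j$. Let $Z_k(x)$ be $\kappa$ times the number of slots at $x$, in generation $k$, that are reached from entry $j$ by a path avoiding that set. A path entering the set cannot reach generation $\ell$. So $Z_\ell$ is the sum of an initial segment of the final list.

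We have $Z_0=\kappa\one_y$. Given $Z_k$, the variables $Z_{k+1}(x)/\kappa$ are independent and binomial, with success probability $1-e^{-\kappa PZ_k(x)}$ and with between $M-1/\kappa$ and $M$ trials. Therefore
\begin{gather*}
\E Z_{k+1}\leq(1+\theta h)P\,\E Z_k,\qquad
\E\la Z_{k+1}\ra^2\leq(1+\theta h)^2\,\E\la Z_k\ra^2+C\kappa\,\E\la Z_k\ra,\\
\E Z_{k+1}(y)\geq(1-Ch)\,\E Z_k(y)-Ch\,\E Z_k(y)^2 .
\end{gather*}
Iterating for $k\leq\ell$, we get
\[
\E\sum_{x\neq y}e^{|x-y|}Z_\ell(x)\leq C\kappa r,\qquad \E\la Z_k\ra^2\leq C\kappa r,\qquad \E Z_\ell(y)\geq(1-Cr)\kappa .
\]
For $r$ small and any $\mu>0$, the survival bound and the Cauchy--Schwarz inequality now give
\[
\kappa/2\leq\E Z_\ell(y)\leq C\mu\kappa/r+\big(C\kappa r\,\Prob(Z_\ell(y)\geq\mu)\big)^{1/2}.
\]
Take $\mu=c_1r$ with $c_1$ small. Then $\Prob(Z_\ell(y)\geq\mu)\geq c_2\kappa/r$. By Markov's inequality, the weighted sum over $x\neq y$ exceeds $\delta\mu$ with probability at most $C\kappa/(c_1\delta)$. This is less than $c_2\kappa/(2r)$ when $r$ is small in terms of $\delta$.

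So for each $j\leq c_0r/\kappa$, with probability at least $c_2\kappa/(4r)$, entry $j$ is the first one with a descendant in generation $\ell$ and the final list is localized. These events are disjoint, and we sum over $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:est}]
Apply \eqref{telescope} with $u^0\equiv1$ and $v^0=0$. Letting $h\to0$ and then $Nh\to\infty$, we see that $a$ is viable if $\bar a$ is. This holds for any pair $a>b>0$, so viability of a rate $D$ implies viability of all rates in $(D,2D)$. By iteration, Assumption \ref{ass:viable} makes $\bar a$ and $a$ viable.

Fix $\eta$ and $R$, put $\delta=\min(1,\eta/(16R))$, and take $r,\mu$ from Lemma \ref{lem:loc}. By Lemmas \ref{lem:single} and \ref{lem:loc}, there are $s_0,c>0$ such that, for each $s\geq s_0$,
\begin{equation}\label{locprob}
\liminf_{h\to0,\ kh\to s}\Prob(\Gamma_k\text{ is localized at some site})\geq c .
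\end{equation}
Suppose that a list is localized at $0$ and that $(U,V)\in\mathcal O(\eta,R)$. Follow its path while $g_s(0)$ increases from $\mu/2$ until it first equals $\mu$. On this stretch,
\[
\la U+V,g_s\ra\leq R,\qquad\la\tau_{\xi_1}V,g_s\ra\leq3R,\qquad
|\la\tau_{\xi_1}V-V,g_s\ra|\geq\frac{\eta\mu}2-4R\delta\mu\geq\frac{\eta\mu}4,
\]
and $\la U,g_s\ra$ increases by at least $\eta\mu/2$. The integral in $G_k$ is therefore at least a constant $c(\eta,R)>0$. The same bound holds for $\Phi_\Gamma(U,V)$ if we only know that $U(0)>\eta$ and $\|U+V\|<R$. The list is independent of $(U,V)$, so by translation invariance the site of localization does not matter.

Insert these bounds and \eqref{locprob} into \eqref{telescope}, and note that $F_0\leq1-e^{-u(0)}$. For bounded data and $t>s_0$, Fatou's lemma gives, as $h\to0$,
\[
1\geq\E\big[1-e^{-u_t(0)}\big]\geq c\,\Prob\big(u_0(0)>\eta,\ \|n_0\|<R\big)+c\int_0^{t-s_0}\Prob\big((u_s,v_s)\in\mathcal O(\eta,R)\big)\,ds .
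\]
The constants do not depend on the data. By truncation and \eqref{stab}, the inequality holds under Assumption \ref{ass:init}. The first probability is positive for suitable $\eta$ and $R$, and both assertions follow.
\end{proof}

Proposition \ref{prop:est} limits the number of meetings between the populations. For a finite set $\Lambda$, put
\[
\mathcal K(\Lambda,\eta,R)=\big\{(u,v):\ \max_\Lambda u\geq\eta,\ \max_\Lambda v\geq\eta,\ \|u+v\|\leq R\big\}.
\]

\begin{lemma}\label{lem:contact}
Under Assumptions \ref{ass:init} and \ref{ass:viable}, for every $\mathcal K=\mathcal K(\Lambda,\eta,R)$,
\[
\sum_{k\geq0}\Prob\big((u_t,v_t)\in\mathcal K\text{ for some }t\in[k,k+1]\big)<\infty .
\]
\end{lemma}

\begin{proof}
The set $\mathcal K$ is compact for the norm with weight $e^{-2|x|}$. For the solution started from $(u,v)$, let
\[
\psi_j(u,v)=\int_0^1\Prob\big(u_t(0)>1/j,\ |v_t(\xi_1)-v_t(0)|>1/j\big)\,dt .
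\]
These functions increase with $j$, and they are lower semicontinuous on $\mathcal K$ by \eqref{stab}. From any point of $\mathcal K$, both populations stay nonzero for a positive time. By Lemma \ref{lem:pos}, the open sets $\{\psi_j>1/j\}$ cover $\mathcal K$, so one of them contains $\mathcal K$.

Since $\E\|n_t\|\leq CR$ for $t\leq1$, there is $R'$ such that, from any point of $\mathcal K$, the expected time spent in $\mathcal O(1/j,R')$ during $[0,1]$ is at least $1/(2j)$. By the strong Markov property, the $k$-th term of the series is at most $2j\int_k^{k+2}\Prob((u_t,v_t)\in\mathcal O(1/j,R'))\,dt$. Proposition \ref{prop:est} concludes the proof.
\end{proof}

\subsection{Persistence of $u$}

Lemma \ref{lem:contact} rules out local coexistence. It still allows space to split into growing domains, each held by one population. To exclude this, we show that $u$ keeps the places it holds. We adapt the block construction of Bezuidenhout and Grimmett \cite{BG} for the contact process, following its presentation in \cite[Section I.2]{Lig}. Assumptions \ref{ass:init} and \ref{ass:viable} are in force.

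For $H\geq1$, consider the Feller diffusion
\[
dy=\big(\iota(t)-(a+H+1)y\big)\,dt+\sqrt{2y}\,dW .
\]
It is a Poisson sum of excursions, started with intensity $y_0\delta_{t=0}+\iota(t)\,dt$ \cite{PY}. The excursion measure gives a mass $\lambda=\lambda(H)>0$ to the paths that exceed $H+1$ at age $1$. Hence, for $T\geq0$,
\begin{equation}\label{seed}
\Prob\Big(\max_{[0,T+1]}y<H+1\Big)\leq\exp\Big(-\lambda\Big(y_0+\int_0^T\iota\Big)\Big).
\end{equation}
Until it reaches $H+1$, a coordinate of \eqref{single} with $D=a$ dominates such a diffusion driven by its own Brownian motion. For $\iota$ we may take any nonnegative lower bound on the inflow from its neighbors.

\begin{lemma}\label{lem:BG}
Let $\varepsilon>0$. There is $H\geq1$ such that, for every large $L$, there are $T\geq1$ and $\eta\in(0,1)$ with the following property. Solve \eqref{single} on $[-L,L]^d$ from $H\one_0$, with zero boundary values, rate $a$, and $\theta-\eta$ in place of $\theta$. Let $S$ be either of the space-time sets
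\[
S_{\rm side}=\big(\{L\}\times[0,L]^{d-1}\big)\times[0,T+1],\qquad S_{\rm top}=[0,L]^d\times[T,T+1].
\]
With probability at least $1-\varepsilon$, there is $(x,t)\in S$ such that $w_t(x)\geq H$ and $\max w_s\geq\eta$ for all $s\leq t$.
\end{lemma}

\begin{proof}
Choose $\beta\in(0,1)$ with $\beta^{1/(d2^d)}<\varepsilon$. By Lemma \ref{lem:single}, we can fix $H$ so that the solution $w$ on $\Z^d$, with rate $a$ and data $H\one_0$, dies out with probability $q<\beta^2$. Let $\lambda=\lambda(H)$. Let $w^L$ be the solution on $\Lambda_L=(-L,L)^d$ with the same data, extended by zero. Define its outflow, its final mass and its total outflow by
\[
\iota_t=a\one_{\Lambda_L^c}\Delta w^L_t,\qquad X=\la w^L_T\ra,\qquad Y=\int_0^T\la\iota_t\ra\,dt .
\]
We first show that
\begin{equation}\label{boundary}
\limsup_{L,T\to\infty}\E e^{-\lambda(X+Y)}\leq q .
\end{equation}
Up to time $T$, we can realize the law of $w$ as $w^L+z$, where $z_0=0$ and
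\[
dz=\big[a\Delta z+\iota+z(\theta-z-2w^L)\big]dt+\sqrt{2z}\,d\widehat B,
\]
with $\widehat B$ independent of $w^L$. After time $T$, continue $w$ with the noise $\widehat B$. Comparing the total mass with a Feller diffusion, \eqref{feller} gives $\Prob(w\text{ dies out}\mid w^L)\geq e^{-\theta(X+Y)}$. Moreover,
\[
X+Y\leq\la w_T\ra+a\int_0^\infty\sum_{|x|_\infty=L-1}w_t(x)\,dt,
\]
and the right side tends to $0$ on the event that $w$ dies out. So for every $\delta>0$,
\[
\Prob(X+Y\leq\delta)\leq e^{\theta\delta}q\qquad\text{and}\qquad\E\big[e^{-\theta(X+Y)};\,X+Y>\delta\big]\to0 .
\]
These two facts give \eqref{boundary}.

By Lemma \ref{lem:single}, (H1) and \eqref{boundary}, we can fix $T_0\geq1$ such that, for all large $L$, we have $\E e^{-\lambda X}<\beta$ at $T=T_0$ and $\E e^{-\lambda(X+Y)}\leq\beta^2$ for all $T\geq T_0$. The mass $\la w^L\ra$ has drift at most $\theta\la w^L\ra-\la w^L\ra^2/|\Lambda_L|$, so $w^L$ dies out. Hence $\E e^{-\lambda X}\to1$ as $T\to\infty$. By continuity, there is $T\geq T_0$ with $\E e^{-\lambda X}=\beta$.

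Decreasing functionals of $w^L$ are positively correlated. Indeed, the one-type lottery chain on $\Lambda_L$ is an increasing function of independent uniform variables, so Harris's inequality applies to it and passes to the limit. It follows that $\E e^{-\lambda Y}\leq\beta$. Let $X^+$ be the part of $X$ in $[0,L)^d$, and let $Y^+$ be the part of $Y$ entering $\{L\}\times[0,L)^{d-1}$. Then $X$ is at most the sum of $2^d$ symmetric copies of $X^+$, and $Y$ is at most the sum of $d2^d$ symmetric copies of $Y^+$. Positive correlation gives
\[
\E e^{-\lambda X^+}\leq\beta^{1/2^d}<\varepsilon,\qquad \E e^{-\lambda Y^+}\leq\beta^{1/(d2^d)}<\varepsilon .
\]
The solution on $[-L,L]^d$ dominates $w^L$. Condition on $w^L$ up to time $T$. Apply \eqref{seed} independently at the sites of the side face from time $0$, and at the sites of $[0,L)^d$ from time $T$. In each of $S_{\rm side}$ and $S_{\rm top}$, the level $H+1$ is reached with probability greater than $1-\varepsilon$.

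On this event, the level $H$ is exceeded in the same set at a rational time. As $\eta\downarrow0$, the solution with growth rate $\theta-\eta$ increases to the original one at every rational time. So for small $\eta$ it still reaches $H$ with probability greater than $1-\varepsilon$. Until then it is continuous and nonzero, so its spatial maximum has a positive lower bound. Decreasing $\eta$ once more completes the proof.
\end{proof}

Fix a small $\varepsilon$ and take $H,L,T,\eta$ from Lemma \ref{lem:BG}. By \eqref{seed} and Lemma \ref{lem:single}, we may choose $L$ so large that the stationary solution with law $\nu_a$ satisfies
\begin{equation}\label{statseed}
\Prob\big(w>H\text{ somewhere in }[-2L,2L]^d\times[0,1]\big)\geq1-\varepsilon .
\end{equation}
To each \emph{cell} $(i,k)$, with $i\in\Z$ and $k\geq1$, attach the center $z_i=2Li\xi_1$, the time $t_k=12kT$, and the sets
\[
\text{core: }\big(z_i+[-2L,2L]^d\big)\times[t_k,t_k+4T],\qquad
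\text{region: }\big(z_i+[-6L,6L]^d\big)\times[t_k,t_k+16T].
\]
The cell is \emph{occupied} if $u\geq H$ somewhere in its core. Let $A_k$ be the event that $(0,k)$ is occupied.

\begin{proposition}\label{prop:persist}
There is $\varepsilon'\geq\varepsilon$, depending only on $\varepsilon$ and tending to $0$ with it, such that $\Prob(A_m\setminus A_{m'})\leq\varepsilon'$ for all large even $m$ and all even $m'>m$.
\end{proposition}

\begin{proof}
\emph{Step 1: From one cell to the next.}
A \emph{move} from $(x,t)$ is defined as follows. Run the process of Lemma \ref{lem:BG}, centered at $x$ and driven by the increments of $B$ after $t$, until a reflected copy of the side event first occurs. Restart it from mass $H$ at the site reached, centered there, until a reflected copy of the top event first occurs. A move succeeds with probability at least $1-2\varepsilon$, and then it lasts between $T$ and $4T$. It changes the first coordinate by an amount in $[L,2L]$ and each other coordinate by an amount in $[0,2L]$, with signs of our choice.

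If $(i,k)$ is occupied, let $\sigma$ be the first time at which $u\geq H$ in its core, and start from the corresponding site, with ties broken by a fixed rule. Make moves with all signs pointing towards $z_{i+1}$, until one ends at a time at least $t_{k+1}$. This takes between $2$ and $12$ moves. From the second move on, each move ends in $z_{i+1}+[-2L,2L]^d$. So a successful route ends in the core of $(i+1,k+1)$. It uses only the noise in the region of $(i,k)$. Define the route towards $z_{i-1}$ in the same way.

For a number $R$ chosen below, call the cell $(i,k)$
\begin{itemize}
\item \emph{failed} if it is occupied and one of its two routes does not succeed;
\item \emph{crowded} if $\|\tau_{z_i}n_t\|>R$ for some $t\in[t_k,t_k+16T]$;
\item a \emph{contact} if $(\tau_{z_i}u_t,\tau_{z_i}v_t)\in\mathcal K([-6L,6L]^d,\eta,R)$ for some $t\in[t_k,t_k+16T]$.
\end{itemize}
Call it \emph{closed} in any of these cases.

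If $(i,k)$ is occupied and not closed, then both cells $(i\pm1,k+1)$ are occupied. Indeed, $u$ dominates the processes along a route as long as $v<\eta$ in the region. If $v$ were at least $\eta$ there before the route ends, then at the first such time $u$ would also be at least $\eta$ somewhere in the region. The cell would then be crowded or a contact.

\smallskip
\emph{Step 2: Failed and crowded cells are rare.}
We claim that, for $R$ large and every finite set $S$ of cells,
\begin{equation}\label{rare}
\Prob(\text{every cell of $S$ is failed or crowded})\leq\varepsilon_1^{|S|},\qquad\varepsilon_1=2(48\varepsilon)^{1/28}.
\end{equation}
Let $(\mathcal F_t)$ be the filtration of the data and the noises. For a given cell, the process
\[
48\varepsilon+\Prob(\text{failed}\mid\mathcal F_{t\vee\sigma})-\Prob(\text{failed}\mid\mathcal F_\sigma)
\]
is a bounded nonnegative martingale, where $\sigma=\infty$ if the cell is not occupied. It starts at $48\varepsilon$, and its final value is at least $1$ if the cell is failed. It is a stochastic integral against the noise in the region of the cell. For disjoint regions these martingales are orthogonal, so their product is a martingale. Any $S$ contains at least $|S|/14$ cells with disjoint regions. Hence all cells of $S$ are failed with probability at most $(48\varepsilon)^{|S|/14}$.

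For crowding, associate with $(i,k)\in S$ the weight $\omega(x)=e^{-|x-z_i|}$ and the cutoff $\chi(t)=\min((t-t_k+1)_+,1)^2$. Let $\rho$ be the first time in $[t_k,t_k+16T]$ at which $\la n_t,\omega\ra\geq R$, or the end of this interval if there is none. We have $\Delta\omega\leq C\omega$ and $(\chi')^2\leq4\chi$. It\^o's formula and Young's inequality give
\[
\la n_\rho,\omega\ra\leq C-\frac12\int_0^\rho\chi\la n^2,\omega\ra\,dt+\int_0^\rho\chi\,\big\la\omega,\sqrt{2u}\,dB+\sqrt{2v}\,dB'\big\ra ,
\]
with $C$ independent of $R$. Sum over $S$, let $\mathcal M$ be the sum of the stochastic integrals, and put $\varphi=\sum_S\chi\one_{\{t\leq\rho\}}\omega$. Then $\varphi\leq C$ and $\int\la\varphi\ra\,dt\leq C|S|$. Therefore
\[
\tfrac12[\mathcal M]=\int\la n,\varphi^2\ra\,dt\leq\frac12\int\la n^2,\varphi\ra\,dt+C|S| .
\]
It follows that $\sum_S\la n_\rho,\omega\ra\leq C|S|+\mathcal M-\frac12[\mathcal M]$. Since $\E e^{\mathcal M-[\mathcal M]/2}\leq1$, all cells of $S$ are crowded with probability at most $e^{(C-R)|S|}$. Choose $R$ with $e^{C-R}\leq(48\varepsilon)^{1/14}$. Summing over the partitions of $S$ into a failed part and a crowded part, and keeping the larger part, proves \eqref{rare}.

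\smallskip
\emph{Step 3: There are few contacts near the axis.}
Let $N_i$ be the number of contacts $(i,k)$ with $k\geq m$. The sequence $(N_i)$ is stationary, and $\E N_0\to0$ as $m\to\infty$ by Lemma \ref{lem:contact}. By the maximal ergodic inequality, with probability at least $1-C\,\E N_0$,
\begin{equation}\label{maximal}
\sum_{|i|\leq\ell}N_i\leq\ell/8\qquad\text{for all }\ell\geq1 .
\end{equation}

\emph{Step 4: Contours.}
We use the contour argument of oriented percolation (see \cite{Dur}). Put $p=(m'-m)/2$. For $0\leq\alpha,\beta\leq p$, draw the cell $(\alpha-\beta,\,m+\alpha+\beta)$ as the unit square centered at $(\alpha,\beta)$. By Step 1, an occupied square whose northern or eastern neighbor is unoccupied is closed.

On $A_m\setminus A_{m'}$, the south-west corner square is occupied and the north-east one is not. So there is a self-avoiding path along interior edges, from the left or top side to the bottom or right side, with occupied squares on its right and unoccupied squares on its left. Let $\ell$ be its length. The integer $\alpha-\beta$ is negative at its start and positive at its end. It increases by one at each eastward or southward step, and decreases by one at the other steps.

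Hence there are at most $2\ell$ possible starting points, and all squares along the path have $|i|\leq\ell$. Moreover, at least half of the steps go east or south, and each of these has a closed square on its right. This gives at least $\ell/4$ distinct closed squares. If \eqref{maximal} holds, at least $\ell/8$ of them are failed or crowded. By \eqref{rare},
\[
\Prob(A_m\setminus A_{m'})\leq C\,\E N_0+\sum_{\ell\geq1}2\ell\,3^\ell\,2^\ell\,\varepsilon_1^{\ell/8}.
\]
We take for $\varepsilon'$ the sum of the series plus $\varepsilon$.
\end{proof}

\subsection{Compactness argument and proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Remark \ref{rem:trivial}, we may suppose that Assumption \ref{ass:viable} holds. By ergodic decomposition, we may suppose that the initial law is ergodic under translations. The solution is an equivariant function of the data and of independent Brownian motions, so it is ergodic too.

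Let $\Q$ be a limit of the laws of the paths shifted by times tending to infinity, or of Ces\`aro averages of these laws. Lemma \ref{lem:contact} and the bound on $\E\|n_t\|$ give
\begin{equation}\label{nocoex}
\Q(u_0\neq0\text{ and }v_0\neq0)=0 .
\end{equation}
In particular, under $\Q$ the component $u$ solves \eqref{single} with rate $a$.

\smallskip
\emph{Step 1: Time averages.}
Fix $\varepsilon$ and the cells as above, and let $A_m(x)$ be the translate of $A_m$ by $x\in\Z^d$. Let $\Q$ be a limit of Ces\`aro averages over the times $t_m$ with $m$ even. It is invariant under the time shift by $24T$. By (H3), the law of $u_0$ under $\Q$ is $\alpha\nu_a+(1-\alpha)\delta_0$ for some $\alpha$, and $\alpha\geq\alpha_0$ by Proposition \ref{prop:est}. The portmanteau theorem and \eqref{statseed} now give, along even $m$,
\begin{equation}\label{averages}
\pi:=\limsup_m\Prob(A_m)\geq\alpha_0(1-\varepsilon),\qquad
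\liminf_m\Prob\big(A_m\setminus A_m(x)\big)\leq\varepsilon\quad\text{for every }x .
\end{equation}

\emph{Step 2: Extinction of $v$.}
Fix an even $m$, large enough for Proposition \ref{prop:persist}, with $\Prob(A_m)\geq\pi-\varepsilon'$. For all large even $m'$,
\[
\Prob(A_{m'}\setminus A_m)=\Prob(A_{m'})-\Prob(A_m)+\Prob(A_m\setminus A_{m'})\leq3\varepsilon' .
\]
Given $x$, use \eqref{averages} to choose such an $m'$ with $\Prob(A_{m'}\setminus A_{m'}(x))\leq2\varepsilon'$. Then
\[
\Prob\big(A_m\setminus A_m(x)\big)\leq\Prob(A_m\setminus A_{m'})+\Prob\big(A_{m'}\setminus A_{m'}(x)\big)+\Prob\big(A_{m'}(x)\setminus A_m(x)\big)\leq6\varepsilon' .
\]
Averaging over $x$, ergodicity gives $\Prob(A_m)(1-\Prob(A_m))\leq6\varepsilon'$. For $\varepsilon$ small, $\Prob(A_m)\geq\alpha_0/2$. Using Proposition \ref{prop:persist} once more,
\[
\Prob(A_{m'})\geq1-13\varepsilon'/\alpha_0\qquad\text{for all even }m'>m .
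\]
Let $\mathcal L$ be the set of limits of the laws of $(u_{t+\cdot},v_{t+\cdot})$ as $t\to\infty$. Every late time interval of length $28T$ contains the time span of the core of some cell $(0,m')$ with $m'$ even. So under any $\Q\in\mathcal L$, $u$ reaches $H$ in $[-2L,2L]^d\times[0,28T]$ with probability at least $1-13\varepsilon'/\alpha_0$. Zero is absorbing and $\varepsilon$ is arbitrary, so $\Q(u_0\neq0)=1$. By \eqref{nocoex}, $v\equiv0$ under $\Q$. The moment bounds then give $\E\,v_t(x)\to0$.

\smallskip
\emph{Step 3: Limit law of $u$.}
The set $\mathcal L$ is compact and stable under time shifts. By Step 2, Lemma \ref{lem:pos} and Dini's theorem for upper semicontinuous functions,
\[
\zeta(\eta):=\sup_{\Q\in\mathcal L}\int_0^1\Q\big(u_r(0)\leq\eta\big)\,dr\longrightarrow0\qquad\text{as }\eta\to0 .
\]
Let $\Q\in\mathcal L$ and $s\geq1$. By tightness, $\Q$ is the shift by $s$ of some $\Q'\in\mathcal L$. For any summable $g\geq0$, Jensen's inequality and translation invariance give
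\[
\E_{\Q'}e^{-\la u_r,g\ra}\leq\E_{\Q'}e^{-\la g\ra u_r(0)}\leq\Q'\big(u_r(0)\leq\eta\big)+e^{-\eta\la g\ra}.
\]
Let $(f_t)$ solve \eqref{single} with rate $a$ from a finitely supported $f\neq0$. Apply (H2) between the times $r$ and $s$, and integrate over $r\in[0,1]$:
\[
\Prob(f_{s-1}=0)\leq\E_\Q e^{-\la u_0,f\ra}\leq\zeta(\eta)+\int_0^1\E e^{-\eta\la f_{s-r}\ra}\,dr .
\]
Let $s\to\infty$ and then $\eta\to0$. By Lemma \ref{lem:single}, $\E_\Q e^{-\la u_0,f\ra}=q(f)$. So $u_0$ has law $\nu_a$ under every $\Q\in\mathcal L$, which proves the theorem.
\end{proof}

\section{Generalization to finite habitats}\label{sec:finite}

Replace $\Z^d$ by a finite abelian group $\mathbb G$ with at least two elements. Replace $\mathcal E$ by a symmetric generating set not containing $0$, and $2d$ by $|\mathcal E|$. This covers discrete tori, complete graphs and the model with two patches. Both populations now die out, at times $\zeta_u$ and $\zeta_v$, and the winner is the one that dies last.

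\begin{theorem}\label{thm:finite}
Let $\theta>0$, $a>b>0$ and $0<p<1$. Start \eqref{syst} on $\mathbb G$ from $(pn_0,(1-p)n_0)$, where $n_0\geq0$ is any nonzero function. Then
\[
\Prob(\zeta_v<\zeta_u)>p .
\]
\end{theorem}

\begin{proof}
We use Section \ref{sec:est}, with $|x|$ the word length and $\xi_1$ any element of $\mathcal E$. Fix $\lambda\geq1$ and $T\geq3$, and let $N=\lfloor T/h\rfloor$. In each generation $0,\dots,N$ of either chain, draw Poisson numbers of \emph{marks} of types 1 and 2, with means $\lambda h\la u\ra$ and $\lambda h\la v\ra$, and order them at random.

Now let $F_k(u,v)$ be the probability, for the neutral chain, that the generations $0,\dots,k$ carry a mark and that the last mark has type 1. Lemma \ref{lem:list} holds with two changes: $\Gamma_0$ consists of the constant function $\lambda h$, and this function is appended at the end of the list after each transition. The law of $\Gamma_k$ is then translation invariant, so $F_k(\tau_\xi U,V)=F_k(U,\tau_{-\xi}V)$. Hence Lemma \ref{lem:jensen} holds for every fixed $(U,V)$, without expectations.

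Suppose that some marks have already been drawn and that $k+1$ generations remain. The neutral probability that the last mark will have type 1 is $1-F_k(v,u)$ if the last mark so far has type 1, and $F_k(u,v)$ otherwise. In both cases, replacing $(U,JV)$ by $(JU,V)$ increases it by at least
\[
\frac{h\gamma}{|\mathcal E|}\min\big(G_k(U,V),\,G_k(V,U)\big).
\]
The sum of the entries of $\Gamma_k$ converges to the solution of \eqref{single} with rate $\bar a$, zero data and immigration $\lambda$ at each site. This solution increases in law with $\lambda$ and with time. So at all times $s\geq1$, its mass exceeds $1$ with probability bounded below, uniformly in $\lambda\geq1$. Appended entries do not affect the initial segments used in Lemma \ref{lem:loc}. By that lemma and translation invariance, if $kh\to s\geq2$, then $\Gamma_k$ is localized at $0$ with probability bounded below in the limit.

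Sum over the steps as in \eqref{telescope}, bound $G_k$ as in Proposition \ref{prop:est}, and let $h\to0$. Since $\Phi_\Gamma(pn_0,(1-p)n_0)=p\,\Phi_\Gamma(n_0,0)$, we obtain
\begin{equation}\label{marks}
\E\int_0^T\lambda\la u_t\ra\, e^{-\lambda\int_t^T\la n_s\ra ds}\,dt\geq p\,\E\Big[1-e^{-\lambda\int_0^T\la w_s\ra ds}\Big]+c\int_0^1\Prob\big((u_t,v_t),(v_t,u_t)\in\mathcal O(\eta,R)\big)\,dt .
\end{equation}
Here $w$ solves \eqref{single} with rate $\bar a$ from $n_0$, and $c=c(\eta,R)$ does not depend on $\lambda$ or $T$. By Lemma \ref{lem:pos}, the last integral is positive for suitable $\eta$ and $R$.

We next check that $\zeta_u\neq\zeta_v$ almost surely. The masses $\la u\ra$ and $\la v\ra$ are Feller diffusions driven by independent Brownian motions, with growth rates that are bounded as long as $\la n\ra$ is bounded. Stop at a fixed time, or earlier if $\la n\ra$ reaches a fixed level. By Girsanov's theorem, an equivalent change of measure makes them independent critical Feller diffusions up to that time. The extinction times of these have no atoms, so ties have probability zero.

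Let $T\to\infty$ and then $\lambda\to\infty$ in \eqref{marks}. The last mark occurs closer and closer to the final extinction time, when only the winner remains. So the left side tends to $\Prob(\zeta_v<\zeta_u)$, while the first term on the right tends to $p$.
\end{proof}

\section{Conclusion and perspectives}\label{sec:concl}

In a homogeneous habitat, branching noise selects the faster of two otherwise identical competitors. On $\Z^d$ the slower one is eliminated, and in a finite habitat the faster one wins more often than its initial share. For the Feller diffusion model, this proves the effect predicted in \cite{KS,WSD,PB,LKD}, without approximation and for all parameters.

Several questions remain. Our argument gives no rate of extinction, whereas the simulations in \cite{PB} suggest exponential decay. It uses continuous masses, through Jensen's inequality, so it does not cover individual-based models as it stands. With three or more diffusion rates, it is not clear which neutral model should serve as the reference. Finally, translation invariance is essential. When $\theta$ varies in space, the deterministic advantage of slow movement competes with the effect proved here, and the phase boundary predicted in \cite{KS,WSD} has still to be established.

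\end{document}
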